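\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{rmk}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\one}{\mathbf 1}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}
\newcommand{\sG}{\mathcal G}
\newcommand{\sI}{\mathcal I}
\newcommand{\sT}{\mathcal T}
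\newcommand{\Oh}{\mathcal O}
\newcommand{\Cbar}{\overline{\mathcal C}}
\newcommand{\Fbar}{\overline F}
\newcommand{\Nbar}{\overline N}
\newcommand{\Vbar}{\overline V}
\newcommand{\wN}{\widetilde N}
\newcommand{\ep}{\varepsilon}
\newcommand{\fie}{\varphi}
\newcommand{\ka}{\kappa}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\La}{\Lambda}
\newcommand{\Si}{\Sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sympl}{Sp}

\begin{document}

\title{On the monodromy of non-Abelian theta functions}
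\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the algebraic monodromy group of the spaces of conformal
blocks at a root of unity of large prime order, for every simple Lie algebra
$\fg$ and every genus $g>4\dim\fg$. The space splits under the automorphisms
of the Dynkin diagram, and the mapping class group, and even the Torelli
group, is Zariski dense in the product of the special linear groups of the
pieces. For $\SU(n)$ this gives the identity component of the closure of the
monodromy of the Hitchin connection at level $p-n$. The case $\fsl_2$ is the
theorem of Larsen and Wang \cite{LW}. We show that modulo $p$ the conformal
blocks become the invariants of a Fock space, on which the Torelli group acts
to first order by cubic Hamiltonians. We then prove a Galois theorem for the
algebra these Hamiltonians generate.
\end{abstract}

\section{Conformal blocks of prime level}

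Let $\fg$ be a simple complex Lie algebra with adjoint group $G$, and $\Si$
a closed oriented surface of genus $g$, with mapping class group $\Mod_g$
and Torelli group $\sI_g$. Fix a prime $p$ and a primitive $p$th root of
unity $q$. Throughout, $p$ is {\em large}, that is, greater than a constant
depending only on $\fg$ and $g$.

The tilting modules of $U_q(\fg)$ with weights in the root lattice, modulo
negligible morphisms, form a modular category $\sC$ (see \cite{AP},
\cite{Le}). Its simple objects are the Weyl modules whose highest weight
$\lambda$ is in the root lattice and in the alcove
$\langle\lambda+\rho,\al_0^\vee\rangle<p$, where $\al_0$ is the highest
short root. We call these weights {\em colours}.

Choose a handlebody bounded by $\Si$ and a disc in $\Si$. For $Y\in\sC$, let
$V(Y)$ be the skein space of ribbon graphs in the handlebody that end in the
disc with colour $Y$. We use two standard facts \cite{Tu}:
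\begin{enumerate}
\item Gluing on the complementary handlebody in $S^3$ gives a perfect pairing
of the two skein spaces.
\item A ribbon graph $T\subset\Si\times[0,1]$ with ends in the disc defines a
linear map between the spaces $V(Y)$. A mapping class $\fie$ fixing the disc
defines automorphisms $\varrho(\fie)$ of the $V(Y)$, natural in $Y$ and unique
up to a common scalar, and
$\varrho(\fie)\,T\varrho(\fie)^{-1}=\fie(T)$. A Dehn twist acts by inserting
its core, with framing $\pm1$, coloured by the sum of all colours weighted by
their quantum dimensions.
\end{enumerate}
In particular we have the projective representation
\begin{equation}
\varrho\colon\Mod_g\to\PGL(V),\qquad V=V(\one).
\end{equation}
The space $V$ has a basis of coloured trivalent graphs. For $\SU(2)$, such
colourings label the Bohr--Sommerfeld fibres that Tyurin \cite{T} uses to
construct non-Abelian theta functions with characteristics. He leaves the
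monodromy of these functions as a question about the combinatorial
representation. This is the question we take up.

There is one visible constraint on the image. The group $\Out\fg$ of diagram
automorphisms acts on $U_q(\fg)$ preserving the ribbon structure. So it acts
on $V$, and by (2) it commutes with $\varrho$. Thus
\begin{equation}
V=\bigoplus_\chi \chi\otimes V_\chi,
\label{eq:split}
\end{equation}
where $\chi$ runs through the irreducible representations of $\Out\fg$. There
are two summands for $A_n$ ($n\ge2$), $D_n$ ($n\ge5$) and $E_6$, three for
$D_4$, and one otherwise. Colouring the core of a single handle by a weight
with trivial stabilizer gives a free orbit of basis vectors. Doing this for
two different handles shows that $\dim V_\chi\ge2$ for every $\chi$.

For $\fg=\fsl_2$, the irreducibility of $\varrho$ comes from an argument of
Roberts \cite{R}, and the density of the image was proved by Larsen and Wang
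\cite{LW}. Detcherry, Godfard and Santharoubane \cite{DGS} treat surfaces with
marked points. These results start from the fact that the eigenvalue of a Dehn
twist determines the colour of its core. In rank $r\ge2$ there are of the order
of $p^r$ colours and at most $p$ eigenvalues, so this starting point is lost.
Andersen and Fjelstad \cite{AF} showed that many quantum representations of
higher rank are in fact reducible. As far as I know, even the irreducibility
of the summands of (\ref{eq:split}) has been open.

\subsection*{The main result}

\begin{thm}\label{main}
Let $\fg$ be any simple Lie algebra and $g>4\dim\fg$. For every sufficiently
large prime $p$, the Zariski closures of $\varrho(\Mod_g)$ and of
$\varrho(\sI_g)$ are both equal to the image of $\prod_\chi\SL(V_\chi)$ in
$\PGL(V)$.
\end{thm}

Let $\mathcal M_n$ be the moduli space of semistable bundles of rank $n$ and
trivial determinant on a curve of genus $g$, and $L$ its theta bundle. As the
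curve varies, the spaces $H^0(\mathcal M_n,L^k)$ carry the projectively flat
connection of Hitchin \cite{H}.

\begin{cor}\label{hitchin}
Let $n\ge3$, $g>4(n^2-1)$, and let $k+n$ be a sufficiently large prime. Then
\[
H^0(\mathcal M_n,L^k)=(V_+\oplus V_-)\otimes\C^{n^g},
\]
and the identity component of the closure of the monodromy group of the
Hitchin connection is the projective image of $\SU(V_+)\times\SU(V_-)$.
\end{cor}

\begin{cor}\label{values}
Let $\fg$ be simply laced, $p$ a sufficiently large prime and
$q^2=e^{2\pi i/p}$. The absolute values of the Reshetikhin--Turaev invariants
of integral homology $3$-spheres defined by $\sC$ are dense in $[0,\infty)$.
\end{cor}

\begin{rmk}
The proof does not cover composite levels or small genus, and it gives no
explicit bound for $p$.
\end{rmk}

The proof has three parts. Sections 2 and 3 are about differential operators
in characteristic $0$, and contain no topology. Section 4 shows that these
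operators govern $\varrho$ modulo $p$. In Section 5 we use them to count the
invariants of $\sI_g$ in $V^{\otimes2}\otimes V^{*\otimes2}$, which determines
the Zariski closure.

\section{Weyl algebras and coisotropic subalgebras}

In this section and the next the ground field is $\C$. Write $H=H_1(\Si)$,
and fix a symplectic basis $a_i,b_i$ with $b_i\cdot a_j=\delta_{ij}$, where
the $b_i$ bound discs in the handlebody.

Let $\fd$ be a semisimple Lie algebra with adjoint group $D$ and a
nondegenerate invariant form $\ka$. The Weyl algebra $W=W(\fd)$ is generated
by the coordinates of $\fd$-valued variables $x_u$, linear in $u\in H$, with
relations
\begin{equation}
[\ka(e,x_u),\ka(f,x_v)]=(u\cdot v)\,\ka(e,f)\qquad\text{for }e,f\in\fd.
\label{eq:ccr}
\end{equation}
Put $z_i=x_{a_i}$ and $y_i=x_{b_i}$. Then $W$ is the ring of polynomial
differential operators on the space $\fd^g$ of tuples $z=(z_1,\dots,z_g)$,
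and $\ka(e,y_i)$ differentiates with respect to $z_i$ in the direction $e$.
The action of $D$ has moment map
\[
\mu_e=\sum_i\ka([e,z_i],y_i)\qquad\text{for }e\in\fd,
\]
and the quantum Hamiltonian reduction
\[
A=A(\fd)=(W/W\mu)^D
\]
is a Noetherian algebra. It contains the ring $\C[\fd^g]^D$ and the {\em cubic
Hamiltonians}
\begin{equation}
\tau(u\wedge v\wedge w)=\ka(x_u,[x_v,x_w]).
\end{equation}
The order of the factors does not matter here, because the structure constants
are totally skew.

Let $\Ga$ be the group of automorphisms of $W$ generated by $\Sympl(H)$ and
the maps $\exp\bigl(t\ad\tau(b_1\wedge a_2\wedge a_3)\bigr)$ for $t\in\C$.
On functions, the latter are the substitutions
\begin{equation}
z_1\mapsto z_1+t[z_2,z_3].
\label{eq:shear}
\end{equation}
The group $\Ga$ commutes with $D$ and fixes $\mu$, so it acts on $A$.

\begin{dfn}
An $A$-module is {\em $\Ga$-stable} if it is isomorphic to its twist by every
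element of $\Ga$. A subspace $\fs\subset\fd$ is {\em coisotropic} if
$\fs^\perp\subset\fs$.
\end{dfn}

\begin{prop}\label{support}
Suppose $g>\dim\fd$, and let $N\ne0$ be a finitely generated $\Ga$-stable
$A$-module. Then there is a semisimple coisotropic subalgebra $\fs\subset\fd$
such that every $f\in\C[\fd^g]^D$ acting locally nilpotently on $N$ vanishes
on $\fs^g$.
\end{prop}

\begin{proof}
The $W$-module $\wN=(W/W\mu)\otimes_AN$ has $N$ as its $D$-invariant part.
It is therefore nonzero, and it is generated by finitely many vectors
$\psi\in N$, which satisfy $\mu_e\psi=0$. For a polynomial $f(z)$ the operator
$\ad f$ is locally nilpotent on $W$. So $f$ is locally nilpotent on $\wN$ if
and only if a power of $f$ kills these generators. Such polynomials form the
ideal of the support $Z\subset\fd^g$ of $\wN$, and $Z\ne\emptyset$. We must
find a semisimple coisotropic $\fs$ with $\fs^g\subset Z$.

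Since $N$ is $\Ga$-stable,
\begin{equation}
\text{\em the set of elements of $W$ locally nilpotent on $\wN$ is
$\Ga$-invariant.}
\label{eq:nil}
\end{equation}
In particular $Z$ is invariant under $\GL_g\subset\Sympl(H)$ and under
(\ref{eq:shear}). Write $\langle z\rangle$ for the linear span of the $z_i$.
As $Z$ is closed, $z\in Z$ implies $\langle z\rangle^g\subset Z$. Let $r$ be
the maximum of $\dim\langle z\rangle$ on $Z$. In Steps 1--3, $\fs$ is any
$r$-dimensional subspace with $\fs^g\subset Z$.

\smallskip\noindent{\em Step 1. $\fs$ is a subalgebra.}
Take independent $z_2,z_3\in\fs$. Since $g>r$, we can complete them to a
spanning set $z_2,\dots,z_g$ of $\fs$. Put $z_1=0$ and apply (\ref{eq:shear}).
The maximality of $r$ gives $[z_2,z_3]\in\fs$.

\smallskip\noindent{\em Step 2. $\fs$ is coisotropic.}
Let $J=\{j_1,\dots,j_r\}$ be a set of indices and $i\notin J$. Every
$\omega\in\bigwedge^{r+1}\fd^*$ defines a polynomial map $v_\omega(z_J)$ with
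values in $\fd$, by
\[
\ka(v_\omega(z_J),w)=\omega(z_{j_1},\dots,z_{j_r},w).
\]
Where the $z_j$ for $j\in J$ are independent, the vectors $v_\omega(z_J)$ span
$\langle z_J\rangle^\perp$. The polynomial $\ka(v_\omega,z_i)$ vanishes on $Z$.
Apply (\ref{eq:nil}) to the Fourier transform in the $i$th variable. We get
that
\begin{equation}
\ka(v_\omega,z_i)\quad\text{and}\quad\ka(v_\omega,y_i)\quad
\text{are locally nilpotent on }\wN.
\label{eq:both}
\end{equation}
The commutator of $\ka(v_{\omega'},y_i)$ with $\ka(v_\omega,z_i)$ is the
function $c=\ka(v_{\omega'},v_\omega)$, and $c$ commutes with both. In
characteristic $0$, two such operators cannot both be locally nilpotent on a
nonzero module on which $c$ is invertible. Hence $\wN[1/c]=0$, that is, $c$
vanishes on $Z$. Taking for $z_J$ a basis of $\fs$, we see that $\fs^\perp$ is
isotropic.

\smallskip\noindent{\em Step 3. $\fs$ contains a regular semisimple element
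of $\fd$.}
Let $t\in\fs$ be generic and $\fd^0$ the generalized null space of $\ad t$ in
$\fd$. Then $\fc=\fs\cap\fd^0$ is a Cartan subalgebra of $\fs$, so it is
nilpotent. The algebra $\fd^0$ is the orthogonal sum of its centre and a
semisimple algebra $\fd'$. The projection $\fc'$ of $\fc$ to $\fd'$ is
nilpotent. It is also coisotropic in $\fd'$, since a vector of $\fd'$
orthogonal to $\fc'$ lies in $\fs^\perp\cap\fd^0\subset\fc$.

Take a Borel subalgebra $\fb\supset\fc'$ of $\fd'$, with nilradical $\fn$.
Then $\fn=\fb^\perp\subset\fc'$. No element of $\fb\setminus\fn$ acts
nilpotently on $\fn$, so $\fc'=\fn$. But $\fn$ is coisotropic only if
$\fd'=0$. Thus $\fd^0$ is a Cartan subalgebra, as required.

\smallskip\noindent{\em Step 4. Some $\fs$ lies in no proper parabolic.}
Let $Z_0$ be an irreducible component of $Z$ on which $\dim\langle z\rangle$
attains the value $r$. If the assertion is false, then $Z_0$ is contained in
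the closed set $D\cdot\fp^g$ for a proper parabolic $\fp$. Choose a generic
point $z^0\in Z_0$. It is a smooth point of $Z$, any $r$ of its entries are
independent, and by Step 3 the entry $z_1^0$ is regular in a Cartan subalgebra
$\ft$.

Let $\Oh$ be the ring of holomorphic germs at $z^0$. We work in the module
$\Oh\otimes_{\C[z]}\wN$ over differential operators with coefficients in
$\Oh$. Some generator $\psi$ remains nonzero there, and every germ vanishing
on $Z$ acts nilpotently on $\psi$.

Choose a $D$-valued germ $d(z_1)$ with $z_1\in\Ad d(z_1)\,\ft$. For
$e\in\fd$, write $\hat e=\Ad d(z_1)\,e$; this is a function of $z_1$ alone.
A parabolic containing $z_1$ contains $\hat\ft$, and only finitely many
parabolics contain $\ft$. The germ of $Z$ is irreducible. So after replacing
$\fp$ by a conjugate containing $\ft$, we have $z_i\in\hat\fp$ for all $i$ on
this germ. Choose root vectors with $\ka(e_\al,e_{-\al})=1$, and an element
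$s\ne0$ of $\ft$ with integer root values such that the roots of $\fp$ are
those with $\al(s)\ge0$. For $i\ge2$ put
\[
\xi_{i,\al}=\ka(\hat e_\al,z_i),\qquad \eta_{i,\al}=\ka(\hat e_\al,y_i).
\]
The only nonzero commutators among these are
$[\eta_{i,\al},\xi_{i,-\al}]=1$.

Let $\al(s)>0$. Then $\hat e_\al\perp\langle z\rangle$ on $Z$, so
$\xi_{i,\al}$ is nilpotent on $\psi$. The same holds for $\eta_{i,\al}$.
Indeed, choose $J\not\ni i$, and a frame of $\fd$ near $z^0$ consisting of some
of the $v_\omega(z_J)$, which form a basis of $\langle z_J\rangle^\perp$, and
of constant vectors $w_l$. In this frame
\[
\eta_{i,\al}=\sum_\omega f_\omega\,\ka(v_\omega,y_i)+\sum_l h_l\,\ka(w_l,y_i),
\]
where the germs $f_\omega,h_l$ do not depend on $z_i$, and the $h_l$ vanish on
$Z$. The terms commute. Those of the first sum are nilpotent on $\psi$ by
(\ref{eq:both}), and those of the second because the $h_l$ are.

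Now consider the vector field $\Theta=\sum_i\ka([\hat s,z_i],y_i)$. It is a
combination of the $\mu_e$ with coefficients on the left, so $\Theta\psi=0$.
Its term $i=1$ vanishes, because $[\hat s,z_1]=0$. Thus
\[
\Theta=\sum_{i\ge2}\sum_\al\al(s)\,\xi_{i,-\al}\eta_{i,\al}
=\sum_{i\ge2}\sum_{\al(s)>0}\al(s)
\bigl(\xi_{i,-\al}\eta_{i,\al}-\eta_{i,-\al}\xi_{i,\al}+1\bigr).
\]
The operators $\xi_{i,\al},\eta_{i,\al}$ with $\al(s)>0$ commute and are
nilpotent on $\psi$. Let $\pi$ be a monomial in them of maximal degree such
that $\pi\psi\ne0$. By the last formula, $\pi\psi$ is an eigenvector of
$\Theta$ with eigenvalue $(g-1)\sum_{\al(s)>0}\al(s)>0$. On the other hand,
$\ad\Theta$ multiplies $\xi_{i,\al}$ and $\eta_{i,\al}$ by $-\al(s)$, and
$\Theta\psi=0$. So the eigenvalue is $\le0$. This contradiction completes
Step 4.

\smallskip
A subalgebra $\fs$ lying in no proper parabolic is semisimple. Otherwise it
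has a nonzero Abelian ideal $\mathfrak a$. Then it either centralizes
$\mathfrak a$, or normalizes the nonzero algebra $[\fs,\mathfrak a]$ of
nilpotent elements. In both cases it lies in a proper parabolic.
\end{proof}

\begin{rmk}
The positivity in Step 4 is the mechanism behind the vanishing of invariants
of $D$-modules along Kirwan--Ness strata; see McGerty and Nevins \cite{MN}.
Here the group $\Ga$ lets us work with ordinary supports.
\end{rmk}

\section{A Galois theorem for cubic Hamiltonians}

Let $\fk=\fg^{\oplus m}$, with adjoint group $K$, and let $\ka$ be a nonzero
rational multiple of its Killing form. Put
\[
\sD=A(\fk)=A(\fg)^{\otimes m},\qquad R=\C[\fk^g]^K\subset\sD,
\]
and let $B\subset\sD$ be the subalgebra generated by the cubic Hamiltonians of
$\fk$. The finite group $\Out\fk$, of order $m!\,|\Out\fg|^m$, acts on $\sD$
and fixes $B$. For $\si\in\Out\fk$, let $\sD_\si$ be the bimodule $\sD$ with
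right action twisted by $\si$.

\begin{thm}\label{galois}
If $g>2\dim\fk$, then the map of bimodules
\begin{equation}
\sD\otimes_B\sD\to\bigoplus_{\si\in\Out\fk}\sD_\si,\qquad
a\otimes b\mapsto\bigl(a\,\si(b)\bigr)_\si,
\label{eq:galois}
\end{equation}
is an isomorphism.
\end{thm}

For fields, this is the usual criterion for an extension to be Galois.

\begin{proof}
Take $\fd=\fk\oplus\fk$ with the form $\ka\oplus(-\ka)$. Then
$A(\fd)=\sD\otimes\sD^\op$, and the cubic Hamiltonians of $\fd$ are the
$\tau\otimes1-1\otimes\tau$. The generators of $\Ga$ act diagonally, commute
with $\Out\fk$, and preserve $B$. So the kernel and cokernel of
(\ref{eq:galois}) are finitely generated $\Ga$-stable $A(\fd)$-modules.

Suppose that one of them, $N$, is nonzero, and let $\fs\subset\fd$ be given by
Proposition~\ref{support}. The functions
$\tau(a_i\wedge a_j\wedge a_l)$ on $\fd^g$ kill the generators of
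$\sD\otimes_B\sD$ and of the $\sD_\si$, so they are locally nilpotent on $N$.
Hence $\fs\perp[\fs,\fs]=\fs$, and therefore $\fs=\fs^\perp$. The intersection
of $\fs$ with either summand $\fk$ is an ideal of $\fs$ on which the Killing
form of $\fk$ vanishes. It is zero by Cartan's criterion. Thus $\fs$ is the
graph of an automorphism of $\fk$.

Put $Y=\operatorname{Spec}R$. We have shown that the support of $N$ in
$Y\times Y$ contains the graph $\Delta_\si$ of some $\si\in\Out\fk$. To get a
contradiction, it is enough to prove that (\ref{eq:galois}) is an isomorphism
near the generic point of each $\Delta_\si$.

Let $Y'\subset Y$ be the open set where the Gram determinant of the first
$\dim\fk$ entries of $z$ is nonzero. The group $\operatorname{Aut}\fk$ acts
freely on its preimage. So $Y'$ is smooth, the localization of $\sD$ is the
ring of differential operators on $Y'$, and the graphs $\Delta_\si$ are
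disjoint in $Y'\times Y'$. Each $\sD_\si$ is supported on one of these graphs,
is nonzero along it, and is a quotient of $\sD\otimes_B\sD$. It remains to
show that $\sD\otimes_B\sD$ has length at most $1$ near each graph. This
follows from two observations.

\begin{enumerate}
\item {\em The vector fields in $B$ span the generic tangent space of $Y$.}
For distinct $i,j,l$, the Hamiltonian $\ka(y_i,[z_j,z_l])$ translates $z_i$
by $[z_j,z_l]$. Generically the $z_j$ with $j\ne i$ span $\fk$, and then so do
their brackets.

\item {\em The differentials of the functions in $B\cap R$ span the cotangent
spaces of $Y'$.} The commutator of $\ka(y_5,[z_1,z_2])$ with
$\ka(z_5,[z_3,z_4])$ is $\ka([z_1,z_2],[z_3,z_4])$. By $\GL_g$-invariance, $B$
contains all the functions
\[
\ka(z_i,[z_j,z_l])\quad\text{and}\quad\ka([z_i,z_j],[z_l,z_n]).
\]
We may assume that $z$ consists of a basis of $\fk$ followed by zeros. Let
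$(\nu_i)$ be a tangent vector at $z$ killed by the differentials of these
functions. The cubic functions give $\nu_i=0$ whenever $z_i=0$. So
$\nu_i=\nu(z_i)$ for an endomorphism $\nu$ of $\fk$. They also give
\[
[\nu e,f]+[e,\nu f]=-\nu^{\mathrm t}[e,f],
\]
where $\nu^{\mathrm t}$ is the transpose with respect to $\ka$. The quartic
functions then say that $\nu^{\mathrm t}$ is skew. Thus $\nu$ is a derivation,
and $(\nu_i)$ is tangent to the orbit of $K$.
\end{enumerate}

Choose $b_1,\dots,b_d\in B\cap R$ that are local coordinates at the generic
point of $Y$, and vector fields $b_{d+1},\dots,b_{2d}\in B$ that form a frame
there. The generator of $\sD\otimes_B\sD$ is killed by all the
$b_j\otimes1-1\otimes b_j$. Since the $b_j$ are fixed by $\si$, the symbols of
these operators cut out the conormal bundle of $\Delta_\si$, as a reduced
scheme, near the generic point of $\Delta_\si$. So the module is holonomic of
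multiplicity at most $1$ there, and has length at most $1$.
\end{proof}

The map (\ref{eq:galois}) is defined over $\Q$, so it is an isomorphism over
$\Q$.

\section{Reduction modulo $p$ and the Fock space}

Put $\Oh=\Z_p[q,\ep]$ with $\ep^2=q-1$. This is a complete discrete valuation
ring with uniformizer $\ep$ and residue field $\F=\F_p$. We now take $\sC$ and
$V(Y)$ over its fraction field $\K$; an embedding of $\K$ in $\C$ recovers
Section~1.

\subsection*{The integral category}

We recall the integral form of $\sC$ (see \cite{AP}, \cite{CL} and
\cite[II.E and II.H]{Ja}). Let $Q$ be the Weyl module over $\Oh$ deforming the
adjoint representation, and $\sT$ the category of direct summands of sums of
tensor powers of $Q$. Its objects are tilting modules, so its $\Hom$ modules
are free and commute with base change to $\K$ and $\F$. It is a ribbon
category. Its reduction modulo $\ep$ is the symmetric category of tilting
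$G_\F$-modules generated by $\fg$. The braiding $c$ and the twist $\theta$
satisfy
\begin{equation}
c^2\equiv1,\quad\theta\equiv1\pmod{\ep^2},\qquad
c^2_{Q,Q}\equiv1+\ep^2\Omega\pmod{\ep^3},
\label{eq:casimir}
\end{equation}
where $\Omega$ is the Casimir tensor of a fixed rational multiple of the
Killing form.

Every colour occurs in $\sT$. Indeed, the monoid of dominant weights of $G$ is
finitely generated. The representations corresponding to its generators are
summands of tensor powers of $\fg$ over $\Q$, hence over $\F$ for large $p$.
Every colour is the top summand of a tensor product of these, and idempotents
lift to $\Oh$.

The multiplicity of a colour as a summand of a tilting module is the same
alternating sum of Weyl multiplicities over $\F$ as over $\K$ \cite{AP}. So
every object of $\sT$ is a sum of colours and of a module that is negligible
over both fields. Dividing by the morphisms that factor through such modules
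gives a ribbon category $\sC_\Oh$, in which every object is a sum of colours
and $\Hom(\lambda,\lambda')=\delta_{\lambda\lambda'}\Oh$. Its generic fibre is
$\sC$. Its special fibre $\Cbar$ is the semisimple symmetric category
$\Ver_p(G)$ of tilting $G_\F$-modules modulo negligible morphisms.

We often use the following principle. A fixed identity between
$G$-equivariant maps of tensor powers of $\fg$, valid over $\Q$, involves
finitely many denominators, and so it holds in $\Cbar$ for large $p$.

\subsection*{The lattice}

Let $\pi$ be the fundamental group of the complement of the disc in $\Si$, and
fix a trivialization of its tangent bundle, which we use to frame loops. For
$\ga\in\pi$, let $P_\ga$ be the automorphism of $V(Q\otimes Y)$ that pushes the
first point around $\ga$. Put
\[
N_\ga=(P_\ga-1)/\ep.
\]

\begin{dfn}
For $Y\in\sC_\Oh$, the module $\La(Y)\subset V(Y)$ is the $\Oh$-span of the
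vectors obtained from the empty graph by applying, in any order, morphisms of
$\sC_\Oh$ in the disc and operators $N_\ga$.
\end{dfn}

\begin{prop}\label{lattice}
$\La(Y)$ is a lattice in $V(Y)$.
\end{prop}

\begin{proof}
Every colour is a summand of a power of $Q$. So $V(Y)$ is spanned by graphs
consisting of one coupon and of strands coloured by $Q$ passing through the
handles. These strands can be created one at a time by pushes, and
$P_\ga=1+\ep N_\ga$. Thus $\La(Y)$ spans $V(Y)$.

For finite generation, it is enough to show that $\La(Y)$ pairs into $\Oh$
with every graph over $\sC_\Oh$ in the complementary handlebody. If a vector
involves $n$ operators $N_\ga$, its pairing is $\ep^{-n}$ times an alternating
sum of $2^n$ graphs in $S^3$. These arise from one graph with $n$ short arcs,
each of which is either kept or replaced by a detour. We claim that this sum
is divisible by $\ep^n$.

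Call a detour {\em free} as long as we sum over both choices for it. Homotope
one free detour back to its short arc, in general position and avoiding the
other short arcs. At the end the alternating sum is zero. So the original sum
is a sum of terms, one for each change of crossing or of framing along the
way. In such a term our detour is no longer free. If it crosses a second free
detour, that one is no longer free either, since the graphs that do not take
it cancel. Thus each term gains a factor $c-c^{-1}$ or $\theta-1$, and loses
at most two free detours. We repeat this until no free detours are left. Every
term then has at least $n/2$ such factors, and each factor is divisible by
$\ep^2$ by (\ref{eq:casimir}).
\end{proof}

\begin{rmk}
The last argument is Goussarov's comparison of detours with double points
\cite{Gou}. For $\fsl_2$, invariant lattices were constructed by Gilmer and
Masbaum \cite{GM1}, who also studied their reductions and the appearance of
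the Johnson homomorphism there \cite{GM2}. Chen and Le \cite{CL} proved
integrality results for general $\fg$. What we need in addition is an explicit
description of the reduction.
\end{rmk}

The functor $\La$ is $\Oh$-linear, so $\La(Y)=\Hom(\one,Y\otimes F)$ for an
object $F\in\sC_\Oh$. The $N_\ga$ are natural in $Y$, so they are
endomorphisms of $Q\otimes F$. We denote reduction modulo $\ep$ by a bar. In
particular
\[
\Vbar=\La(\one)/\ep\La(\one)=\Hom_{\Cbar}(\one,\Fbar).
\]
Put $E=H\otimes\fg$.

\begin{prop}\label{fock}
For a suitable rational multiple $\ka$ of the Killing form, independent of
$p$, the following hold.
\begin{enumerate}
\item There is a morphism $x\colon E\otimes\Fbar\to\Fbar$ satisfying
(\ref{eq:ccr}), such that $\Nbar_\ga=\ad x_u$, where $u\in H$ is the class of
$\ga$.
\item $\Fbar$ is the Fock space $\Sym(\fg^{\oplus g})$ formed in $\Cbar$, with
the $z_i$ acting by multiplication and the $y_i$ by differentiation.
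\item The action $\bigoplus_nE^{\otimes n}\to\Fbar\otimes\Fbar{}^*$ is an
epimorphism. In particular, $\Fbar$ is a simple module with only scalar
endomorphisms.
\end{enumerate}
\end{prop}

\begin{proof}
Since $P_\ga\equiv1\pmod\ep$, the operator $\Nbar_\ga$ is additive in $\ga$.
Pushing two parallel strands around $\ga$ differs from pushing them one after
the other only by changes of crossing and framing. By (\ref{eq:casimir}) these
do not matter modulo $\ep^2$. Pushing commutes with a lift $Q\otimes Q\to Q$
of the Lie bracket. Hence $\Nbar_\ga$ is a derivation of $\fg$ with operator
coefficients. The complex
\[
0\to\fg\xrightarrow{\ \ad\ }\End\fg\to\Hom(\fg\otimes\fg,\fg)
\]
expressing that all derivations are inner is exact and split over $\Q$, hence
in $\Cbar$. This defines $x_u$.

Now push two different points around $\ga$ and $\delta$, of classes $u$ and
$v$. To interchange the order of the two pushes we must change one crossing
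for each intersection point of the loops. So their commutator is a product of
conjugates of $c^{\pm2}$ by pure braids, with total exponent $u\cdot v$ up to
a universal sign. All pure braids are $\equiv1\pmod\ep$. Comparing terms of
order $\ep^2$ gives
\[
[\ad x_u\otimes1,\,1\otimes\ad x_v]=\pm(u\cdot v)\,\Omega
\quad\text{on }\fg\otimes\fg\otimes\Fbar.
\]
This is the infinitesimal surface braid relation \cite{Be}, and it is
(\ref{eq:ccr}) for the form $\ka$ with Casimir tensor $\pm\Omega$. This proves
(1).

We next prove the analogue of (3) for $S=\Sym(\fg^{\oplus g})$. Restriction to
the principal $\SL_2$ induces a symmetric tensor functor
$\Cbar\to\Ver_p(\SL_2)$ \cite[\S4.3]{O}. It is faithful and exact, since
$\Cbar$ is semisimple. It takes $\fg$ to a sum of simple objects $L$ of
dimensions $2m_j+1\ge3$, where the $m_j$ are the exponents of $\fg$. For a
simple object $L$ of dimension $\ge2$ we have $\Sym^nL=0$ for $n>p-\dim L$
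\cite{EOV}. So $\Sym L$ lives in degrees $<p$. Therefore the projector to
degree $0$ is a polynomial in the Euler operator, and differentiation gives a
perfect pairing of $\Sym^nL^*$ with $\Sym^nL$. Composing a differentiation,
the projector and a multiplication, we obtain all of
$\Sym L\otimes(\Sym L)^*$. Taking the tensor product over the summands $L$ of
$\fg^{\oplus g}$ proves (3) for $S$.

Finally, the empty graph gives a vacuum $\one\to\Fbar$, which generates
$\Fbar$ under $x$ by the definition of $\La$. It is killed by the $y_i$,
because $b_i$ bounds a disc in the handlebody. So $\Fbar$ is a nonzero
quotient of the simple module $S$, and $\Fbar=S$.
\end{proof}

On $\Fbar=S$, the moment map $\mu$ is the derivation extending the adjoint
action. This is the natural action of $\fg$ on objects of $\Cbar$. In
particular,
\begin{equation}
\mu\text{ vanishes on the image of every morphism }\one\to\Fbar.
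\label{eq:moment}
\end{equation}

\subsection*{The Torelli group}

For a Torelli element $\fie$ fixing the disc, sending $\ga$ to the class of
$\ga^{-1}\fie(\ga)$ in $[\pi,\pi]/[\pi,[\pi,\pi]]$ defines a map
$J(\fie)\colon H\to\bigwedge^2H$. Johnson \cite{Jo} proved that the image of
$J$ is $\bigwedge^3H$, where $a\wedge b\wedge c$ is identified with the map
\begin{equation}
u\mapsto(a\cdot u)\,b\wedge c+(b\cdot u)\,c\wedge a+(c\cdot u)\,a\wedge b.
\label{eq:johnson}
\end{equation}

\begin{prop}\label{torelli}
For a Torelli element $\fie$, the operator $\varrho(\fie)$ can be scaled so
that it preserves $\La$ and $\varrho(\fie)=1+\ep t$, where $t\in\End F$ and
\[
\bar t=\pm\tau(J(\fie))+\text{\rm scalar}.
\]
\end{prop}

\begin{proof}
We have
\begin{equation}
\varrho(\fie)P_\ga\,\varrho(\fie)^{-1}=\theta_Q^{\,n}P_{\fie(\ga)},
\label{eq:conj}
\end{equation}
where the integer $n$ accounts for the framing. So $\varrho(\fie)\La$ is again
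a system of lattices stable under the $N_\ga$. Scale $\varrho(\fie)$ so that
this system is contained in $\La$ but not in $\ep\La$. Its image in $\Fbar$ is
a nonzero submodule. By Proposition~\ref{fock} and Nakayama's lemma,
$\varrho(\fie)\La=\La$. Since $\fie$ acts trivially on $H$, the reduction of
$\varrho(\fie)$ commutes with the $x_u$, and so it is a scalar. Scaling again,
we get $\varrho(\fie)=1+\ep t$.

Let $\ga$ have class $u$, and write $J(\fie)u=\sum v\wedge w$. The terms of
order $\ep^2$ in (\ref{eq:conj}) give
\[
[\bar t,\ad x_u]=\pm\sum[\ad x_v,\ad x_w]+\text{scalar}
=\pm\sum\ad[x_v,x_w]+\text{scalar}.
\]
Here $[x_v,x_w]$ denotes the bracket of $\fg$, and the second equality holds
because the Casimir operator is a scalar on $\fg$. Projecting $\End\fg$ to
$\ad\fg$, we get $[\bar t,x_u]=\pm\sum[x_v,x_w]$. By (\ref{eq:ccr}) and
(\ref{eq:johnson}), the sum is $[\tau(J(\fie)),x_u]$. So
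$\bar t\mp\tau(J(\fie))$ commutes with all the $x_u$, and is a scalar.
\end{proof}

\section{Application: the monodromy group}

Every $G$-invariant tensor in $E^{\otimes n}$ defines an operator on $\Vbar$.
Over $\Q$, every element of $A(\fg)$ is represented by an invariant tensor. By
Proposition~\ref{fock} and (\ref{eq:moment}), a fixed invariant tensor
representing zero in $A(\fg)$ acts by zero on $\Vbar$ for large $p$. Thus any
{\em finite} set of identities in $A(\fg)$, or in its tensor powers, holds for
the corresponding operators when $p$ is large. The next statement shows that
finitely many operators are enough.

\begin{prop}\label{generate}
There is a finite set of invariant tensors over $\Q$ whose operators generate
$\End\Vbar$ for all large $p$.
\end{prop}

\begin{proof}
The category $\Cbar$ is semisimple, and its morphisms come from morphisms of
$G_\F$-modules. So by Proposition~\ref{fock}\,(3), the invariant tensors over
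$\F$ of all degrees give all of $\End\Fbar$, and hence all of $\End\Vbar$.

For $p>\dim E$, the modules $\bigwedge^iE$ are summands of tensor powers of
$E$. In the exact Koszul complex
\[
0\to\textstyle\bigwedge^nE\to\cdots\to
\displaystyle\bigoplus_{a+b=n-2}E^{\otimes a}\otimes
\textstyle\bigwedge^2E\otimes E^{\otimes b}\to E^{\otimes n}\to\Sym^nE\to0
\]
of $G_\F$-modules, the terms before $\Sym^nE$ are sums of tensor products of
exterior powers, so they are tilting. The cokernel of an injection of modules
with good filtrations has a good filtration, and such modules have no higher
cohomology \cite[II.4]{Ja}. So the complex remains exact on taking invariants.
This has two consequences:
\begin{enumerate}
\item The dimension of $(\Sym^nE)^G$ is the same over $\F$ as over $\Q$. Hence
all invariants over $\F$ are reductions of invariants over $\Z$.
\item An invariant tensor of degree $n$ that maps to zero in $\Sym^nE$ is a sum
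of invariant tensors, each skew in two adjacent places. By (\ref{eq:ccr}), it
acts as an invariant tensor of degree $n-2$.
\end{enumerate}
The ring $(\Sym E_\Z)^{G_\Z}$ is finitely generated, by Seshadri's theorem
\cite{S}. Take the symmetric tensors corresponding to a set of homogeneous
generators. By (1), (2) and induction on the degree, they have the required
property.
\end{proof}

\begin{prop}\label{count}
If $g>2m\dim\fg$ and $p$ is large (for this $m$), then
\[
\dim\End_{\sI_g}(V^{\otimes m})\le m!\,|\Out\fg|^m.
\]
\end{prop}

\begin{proof}
The commutant of $\sI_g$ meets $\End(\La(\one)^{\otimes m})$ in a saturated
submodule, so its dimension equals that of its reduction. The cubic
Hamiltonians of $\fk=\fg^{\oplus m}$ are the sums of those of the $m$ factors.
By Proposition~\ref{torelli} and the surjectivity of $J$, every element of the
reduction commutes with them. So it is enough to bound the dimension of the
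space of $X\in\End(\Vbar{}^{\otimes m})$ that commute with all the $\tau$.

Let $\mathcal F\subset\sD=A(\fg)^{\otimes m}$ be the finite set obtained by
placing the tensors of Proposition~\ref{generate} in each factor. Using
Theorem~\ref{galois} over $\Q$, choose
$e_\si=\sum_ja_{\si j}\otimes b_{\si j}\in\sD\otimes\sD$ mapping to
$1\in\sD_\si$ and to $0$ in the other summands. Modulo the sub-bimodule
generated by the $\tau\otimes1-1\otimes\tau$, we have
\[
1\otimes1\equiv\sum_\si e_\si,\qquad
\si(f)\,e_\si\equiv e_\si f\quad\text{for }f\in\mathcal F.
\]
Written out, these are finitely many identities in $\sD\otimes\sD$. So for
large $p$ we can apply them to $X$, letting $a\otimes b$ send $X$ to $aXb$.
The sub-bimodule sends $X$ to zero. Thus the operators
$X_\si=\sum_ja_{\si j}Xb_{\si j}$ satisfy
\[
X=\sum_\si X_\si,\qquad \si(f)X_\si=X_\si f\quad\text{for }f\in\mathcal F.
\]
The set $\mathcal F$ generates $\End(\Vbar{}^{\otimes m})$. By Schur's lemma,
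for each $\si$ the second system has at most a line of solutions. Hence the
dimension is at most $|\Out\fk|$.
\end{proof}

We finish with the argument known as Larsen's alternative (see Katz
\cite{K}). Proposition~\ref{torelli} excludes its finite case.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\sG\subset\GL(V)$ be the preimage of the Zariski closure of
$\varrho(\sI_g)$. It is contained in $\Pi=\prod_\chi\GL(V_\chi)$. The mapping
class group representations of a modular category over $\C$ are semisimple, by
a theorem of Godfard \cite{God}. (For simply laced $\fg$ this also follows
from the unitarity of a Galois conjugate \cite{W}.) Since $\sI_g$ is normal in
$\Mod_g$, the group $\sG$ is reductive.

Put $d_\chi=\dim\chi$. As a $\Pi$-module, $V\otimes V$ contains each
$\Sym^2V_\chi$ and each $\bigwedge^2V_\chi$ with multiplicity $d_\chi^2$, and
each $V_\chi\otimes V_{\chi'}$ for $\chi\ne\chi'$ with multiplicity
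$2d_\chi d_{\chi'}$. Hence
\[
\dim\End_\Pi(V\otimes V)=2\Bigl(\sum_\chi d_\chi^2\Bigr)^2=2\,|\Out\fg|^2.
\]
This is the bound of Proposition~\ref{count} for $m=2$. So $\sG$ and $\Pi$
have the same invariants in $V^{\otimes2}\otimes V^{*\otimes2}$, and therefore
the same commutant on $\End V$. Being reductive, they have the same submodules
in $\End V$. In particular the $\fsl(V_\chi)$ are nontrivial, irreducible and
pairwise nonisomorphic $\sG$-modules.

The Lie algebra of $\sG$ is a $\sG$-submodule of
$\bigoplus_\chi\mathfrak{gl}(V_\chi)$. For each $\chi$, it therefore either
contains $\fsl(V_\chi)$ or projects to the scalars in $\mathfrak{gl}(V_\chi)$.
In the second case, $\sI_g$ has finite image in $\PGL(V_\chi)$. This image is
nontrivial, since $\fsl(V_\chi)$ is irreducible. It is a $p$-group, because by
Proposition~\ref{torelli} all ratios of eigenvalues of $\varrho(\fie)$ reduce
to $1$ in characteristic $p$. So it has a nontrivial central element. A lift
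of this element spans an invariant line in
$\End V_\chi/\text{scalars}\cong\fsl(V_\chi)$, a contradiction.

Thus $\sG\supset\prod_\chi\SL(V_\chi)$. Conversely, $\varrho(\Mod_g)$ lies in
the image of $\Pi$. The quotient of that image by the image of
$\prod_\chi\SL(V_\chi)$ is Abelian, and $\Mod_g$ is perfect for $g\ge3$. So
$\varrho(\Mod_g)$ lies in the image of $\prod_\chi\SL(V_\chi)$.
\end{proof}

Suppose now that $\fg$ is simply laced. Then $\sC$ depends only on $q^2$. For
$q^2=e^{2\pi i/p}$ it is the root lattice part of the unitary category of
level $p-h$, where $h$ is the Coxeter number (\cite{Le}, \cite{W}). The
closure of $\varrho(\sI_g)$ in the usual topology is then a compact subgroup
of the image of $\prod_\chi\SU(V_\chi)$, with the same complexification. So it
is the whole image.

\begin{proof}[Proof of Corollary \ref{hitchin}]
By Laszlo \cite{La}, the Hitchin connection is the connection on the conformal
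blocks of the WZW model. By Andersen and Ueno \cite{AU}, its monodromy is the
Reshetikhin--Turaev representation of $\fsl_n$ at level $k$. Since $p=k+n$ is
prime to $n$, the corresponding category is the product of $\sC$ and a pointed
modular category with $n$ simple objects (compare the splitting in \cite{Le}).
The second factor gives a Weil representation of dimension $n^g$, which has
finite projective image and is trivial on $\sI_g$. The first gives
$V=V_+\oplus V_-$, to which the preceding paragraph applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{values}]
Fix $g>4\dim\fg$. The two handlebodies of $S^3$ define vectors $v,v'$ in the
$\Out\fg$-invariant summand of $V$. Scale them to length $1$. Then
$|\langle v',v\rangle|=\delta^{-g}$, where $\delta^2>1$ is the global
dimension of $\sC$. Regluing the handlebodies by $\fie\in\sI_g$ gives an
integral homology sphere. Its invariant, normalized to be $1$ for $S^3$, has
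absolute value $\delta^g|\langle v',\varrho(\fie)v\rangle|$. By the density in
$\prod_\chi\SU(V_\chi)$, these numbers are dense in $[0,\delta^g]$. The
invariant is multiplicative under connected sums, so its absolute values are
dense in $[0,\infty)$.
\end{proof}

\end{document}
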